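\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fl}{\mathscr{F}\ell}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\oM}{\overline{M}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{On the Hecke Orbit Conjecture for Shimura Varieties at Arbitrary Primes}
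\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
Chai and Oort conjectured that prime-to-$p$ Hecke orbits are Zariski dense in central leaves. We prove a $p$-adic form of this conjecture whose statement needs no integral model: the Hecke orbit of a point of good reduction computes the supremum norm of modular forms on the fiber of the Hodge--Tate period map through that point. The result holds at every prime for all compact Shimura varieties, exceptional types included, and for all Shimura varieties of abelian type. It holds at almost all primes for every Shimura variety. In these cases we deduce the full conjecture for canonical integral models of any parahoric level, under a weak approximation condition which is automatic at hyperspecial level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and history.}
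A central leaf in the reduction modulo $p$ of a Shimura variety is a locus on which the $p$-divisible group with additional structure, or more generally the shtuka, has a fixed geometric isomorphism class. Hecke correspondences away from $p$ do not change this class. Chai and Oort predicted that they obey no other constraint; see \cite[Conjecture 3.2]{Ch06} and \cite[Question 8.2.1]{KS}.

\begin{conj}\label{conj}
The prime-to-$p$ Hecke orbit of an $\overline{\mathbb F}_p$-point $x$ is Zariski dense in the central leaf $C(x)$.
\end{conj}

Chai \cite{Ch95} proved this for ordinary points of Siegel modular varieties. Chai and Oort treated all points of these varieties, using work of Yu on Hilbert modular varieties \cite{Ch05}. Xiao \cite{Xi} extended their method to PEL types A and C at unramified primes. Her theorem concerns components of Newton strata that contain a hypersymmetric point, and it imposes conditions on the splitting of $p$. Van Hoften \cite{vH} settled the ordinary case in Hodge type. The strongest earlier result we know of is due to D'Addezio and van Hoften \cite{DvH}, who prove the conjecture in Hodge type at odd primes of hyperspecial level. They rely on Kret and Shin \cite{KS} for the discrete part, which says that the orbit meets every component of the leaf; see also \cite{vHX}.

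The conjecture makes sense well beyond this setting. Pappas and Rapoport \cite{PR} define canonical integral models at parahoric level. Bakker, Shankar and Tsimerman \cite{BST} and Madapusi and Youcis \cite{MY} construct canonical models of exceptional Shimura varieties, but only at sufficiently large primes. We work on the generic fiber instead, which gives access to the small and ramified primes as well.

\subsection{Overview of results.}
Let $(G,X)$ be a Shimura datum and let $p$ be a prime. Put $C=\mathbb C_p$, let $k$ be its residue field, and fix an isomorphism $C\cong\mathbb C$. We say that \emph{condition $(\dagger)$ holds} if each $\Q$-simple factor of $(G^{\ad},X^{\ad})$ satisfies at least one of the following:
\begin{itemize}
\item[(a)] it is anisotropic over $\Q$, that is, its Shimura varieties are compact;
\item[(b)] it is of abelian type;
\item[(c)] $p$ lies outside a finite set depending only on this factor, specified in Section \ref{good}.
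\end{itemize}
Cases (a) and (b) impose nothing on $p$ or on $G_{\Q_p}$.

Let $H$ be the simply connected cover of $G^{\mathrm{der}}$, and let $\ell\ne p$ be a prime at which $H$ is split. Let $\mathbf M$ be the inverse limit, over all levels, of the Berkovich spaces over $C$ of the connected Shimura varieties for $H$. It carries the Hodge--Tate period map $\pi:\mathbf M\to\Fl$ to a flag variety. The fibers of $\pi$ are stable under $H(\Q_\ell)$, and they play the role of Igusa varieties over central leaves \cite{CS}.

Let $\mathbf M^\circ\subseteq\mathbf M$ be the locus of potentially good reduction in the $\ell$-adic sense (Proposition \ref{model}). For compact Shimura varieties it is all of $\mathbf M$. A \emph{modular form} is a section $f$ of a power of the logarithmic canonical bundle at some finite level. We measure $|f|$ by a metric pulled back from $\Fl$.

\begin{thm}\label{main}
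Assume $(\dagger)$. Let $y\in\Fl(C)$, and let $z$ be any point of $\pi^{-1}(y)\cap\mathbf M^\circ$. Then for every modular form $f$,
\[
\sup_{g\in H(\Q_\ell)}|f(gz)|=\sup_{w\in\pi^{-1}(y)}|f(w)|.
\]
Consequently, the closures of the $H(\Q_\ell)$-orbits in $\pi^{-1}(y)\cap\mathbf M^\circ$ all contain one and the same nonempty set, namely its Shilov boundary.
\end{thm}

This implies the Hecke orbit conjecture on any canonical model, however that model is constructed.

\begin{thm}\label{HO}
Assume $(\dagger)$, and assume that $G(\Q)_+$ is dense in $G(\Q_p)$. Let $\mathscr S$ be a canonical integral model of parahoric level in the sense of \cite[Conjecture 4.2.2]{PR}, or a limpid integral canonical model in the sense of \cite{MY}. Then Conjecture \ref{conj} holds for every $x\in\mathscr S(k)$.
\end{thm}

Here $G(\Q)_+$ is the stabilizer of a connected component of $X$. The density assumption holds when $G$ is unramified at $p$, and when $G$ is adjoint \cite{Sa}. Some such assumption is needed, because at parahoric level the Hecke operators need not be transitive on the connected components of the Shimura variety \cite{Ok}.

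\begin{cor}\label{special}
Conjecture \ref{conj} holds for the limpid integral canonical models of hyperspecial level in the following cases:
\begin{enumerate}
\item for every Shimura datum, at all but finitely many primes;
\item for data of abelian type at every hyperspecial prime, including $p=2$, and for data of pre-abelian type at every odd hyperspecial prime;
\item for compact Shimura varieties, at every prime at which such a model exists.
\end{enumerate}
\end{cor}

In particular, the density statement of \cite[Theorem 1.2]{Xi} holds without either of its two assumptions.

\subsection{Overview of strategy.}
The proofs in \cite{Ch05,Xi,DvH} study formal neighborhoods inside a leaf by means of a rigidity theorem. We use neither rigidity nor hypersymmetric points. We prove the theorem for the basic fibers of $\pi$ and then pass to the limit. There are four steps.
\begin{itemize}
\item We call a point \emph{periodic} if a cocompact lattice in $H(\Q_\ell)$ nearly fixes it. Periodic points are basic, and near them the Shimura variety is modeled on a local Shimura variety. This step is related to Cherednik's method of elliptic elements \cite{Va} and to the uniformization of \cite{RZ}. Uniformization for limpid models is announced in \cite{MY} as work of Lee and Madapusi.
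\item Every Hecke orbit of good reduction accumulates on the closure of the periodic locus. The prototype is Chai's observation that orbit closures contain supersingular points \cite{Ch95}. In the compact case we replace Ekedahl--Oort strata by the Newton strata of crystalline companions, using an isotriviality argument in the spirit of \cite{Ko,Ts}.
\item Each basic fiber is a single orbit closure. We count the fixed points of a large Hecke correspondence once over $\mathbb C$ and once fiber by fiber. Trace asymptotics are also the main tool of \cite{KS}, and localization at elliptic fixed points of the flag variety appears in \cite{HKW}.
\item The supremum of $|f|$ over a fiber satisfies a maximum principle as the fiber varies. This is a non-archimedean counterpart of results of Wermer and S{\l}odkowski on uniform algebras \cite{Sl}. It carries the theorem from the basic fibers to all others.
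\end{itemize}

\subsection{Paper outline.}
Section \ref{prelim} collects the facts we quote and defines the good reduction locus. Sections \ref{periodic}--\ref{cts} carry out the four steps in order. Section \ref{proof} proves the results stated above.

\subsection{Future directions.}
We do not prove Theorem \ref{main} for a $\Q$-simple datum that is both isotropic and not of abelian type, at the finitely many primes excluded in (c). The missing ingredient is control of the boundary in Propositions \ref{model} and \ref{spec}. We also do not construct canonical models at new primes. Where none is known, Theorem \ref{main} is the unconditional statement.

\section{Preliminaries}\label{prelim}
We assume $(\dagger)$ from now on.

\subsection{Connected Shimura varieties and Hecke symmetries.}
Analytic spaces are Berkovich spaces over $C$, unless we explicitly pass to adic spaces. Affinoids are strictly affinoid. A point is \emph{classical} if it is defined over $\overline\Q_p$; such points are dense. A \emph{geometric point} has values in a complete algebraically closed extension of $C$.

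Let $X^+$ be a component of $X$, of dimension $d$, with compact dual $\check X$. Put $\Lambda=H(\Q_\ell)$ and
\[
M=M_K=H(\Q)\backslash X^+\times H(\mathbb A_f)/K .
\]
We take $K=K_pK_\ell K^{p\ell}$ neat and small. In particular $K$ is a product over the $\Q$-simple factors, $K_p$ is a torsion-free product over the $\Q_p$-simple factors, and $K_\ell$ is torsion-free and pro-$\ell$. Shrinking $K_\ell$ gives a $K_\ell$-torsor $\tM\to M$, on which we let $\Lambda$ act from the left. Shrinking $K_p$ gives a $K_p$-torsor $M_\infty\to M$. A subscript $\infty$ denotes pullback to $M_\infty$. A subset of $M$ is \emph{stable} if its preimage in $\tM$ is $\Lambda$-stable.

The variety $M$ is finite \'etale over a Shimura variety for $G^{\ad}$, and $\Lambda$ is compactly generated. Hence $\tM$, its $\Lambda$-action, and the equivariant $p$-adic local system $\mathbb V_p$ attached to $\Lie H$ are defined over a finite extension $L/\Q_p$. We enlarge $L$ freely. A point $z\in\tM$ above $M(L)$ gives a Galois representation $\rho_z$ with values in $K_\ell$, and $\rho_{gz}=g\rho_zg^{-1}$ on an open subgroup. We call $z$ \emph{unramified} if inertia has finite, hence trivial, image.

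Cocompact lattices in $\Lambda$ are finitely generated, and they are Zariski dense by Borel's density theorem. We often use the following remark.

\begin{lem}\label{bounded}
Consider an algebraic representation of a semisimple group over $\Q_\ell$ or $\Q_p$. If a vector has bounded orbit under a finite index subgroup of the group of rational points, then every isotropic simple factor fixes it.
\end{lem}
\begin{proof}
The orbit map of a unipotent one-parameter subgroup is a bounded polynomial, so it is constant. Such subgroups generate the isotropic factors.
\end{proof}

\subsection{Period maps and local Shimura varieties.}
Let $\cH$ be the filtered flat bundle of Lie algebras on $M$ attached to $\Lie H$. The Kodaira--Spencer map identifies $\cH/\mathrm{Fil}^0$ with the tangent bundle. The following facts hold for all Shimura data and all primes.

\smallskip
(P1) Let $\oM$ be a smooth projective toroidal compactification of $M$. Its logarithmic canonical bundle $\omega$ is big. Let $\oM_\infty=\varprojlim\oM_n$ be the tower of normalizations of $\oM$ in the layers of $M_\infty$. There is a $K_p$-equivariant map of diamonds $\pi:\oM_\infty\to\Fl$, and over $\oM_\infty$ the bundle $\omega$ is the pullback of an equivariant line bundle on $\Fl$. Both are compatible with Hecke correspondences away from $p$ \cite[\S4.4]{BP}, \cite{RC}. A continuous $K_p$-invariant metric on that line bundle thus gives a Hecke-invariant metric on $\omega$. Its choice does not affect Theorem \ref{main}.

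\smallskip
(P2) The local system $\mathbb V_p$ is de Rham, with associated filtered connection $\cH$, compatibly with Hecke correspondences \cite[Theorem 5.3.1]{DLLZ}. Modifying $\mathbb V_p\otimes\cO$ by the de Rham lattice gives a bundle $\cE$ of Lie algebras on the relative Fargues--Fontaine curve. It has slopes in $[-1,1]$ and is pulled back from $\Fl$ \cite[\S3]{CS}. Its fiber at the point $\infty$ of the curve is $\cH$. Horizontal sections of $\cH$ give sections of the completion of $\cE$ at $\infty$.

We fix a continuous $K_p$-invariant norm on $\cE|_\infty$ over $\Fl$. It gives a Hecke-invariant norm on $\cH$, which we scale so that $\|[\xi,\xi']\|\le\|\xi\|\|\xi'\|$. A point is \emph{basic} if $\cE$ is semistable there. The basic locus $\Omega\subseteq\Fl$ is open.

\smallskip
(P3) After a finite extension of $L$, each classical point has a neighborhood on which $\mathbb V_p$ is horizontal semistable \cite{Sh}. So there is a $(\varphi,N)$-module $D$, functorial in the neighborhood and the local system, such that $D\otimes L$ is the space of horizontal sections of $\cH$, and $D$ specializes to $D_{\mathrm{st}}$ at the given point.

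\smallskip
(P4) Let $G'$ be a product of $\Q_p$-simple factors of $H^{\ad}$. The Hodge cocharacter $\mu$ and the basic class define a local Shimura variety $\cM_\infty$ for $G'$. It has an action of $G'(\Q_p)\times J$, where $J$ is the group of $\Q_p$-points of an inner form of $G'$. It is the $J$-torsor of trivializations of the $G'$-bundle over the basic locus of the flag variety of $G'$. The quotient $\cM=\cM_\infty/K_p$ is smooth and without boundary. The de Rham period map makes $\cM$ an \'etale covering of the admissible locus \cite{SW,FS}.

The basic locus and the admissible locus are connected \cite[Theorem 1.1]{GL}. Hence every connected component of $\cM$ surjects onto the admissible locus, and onto the basic locus modulo $K_p$. Factors on which $\mu$ is trivial contribute discrete sets to $\cM$. If there are none, then $\cM$ has finitely many connected components \cite{HZ,GLX}.

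\subsection{The good reduction locus.}\label{good}
Consider a simple factor in case (b) or (c). In case (b), a datum of Hodge type with the same adjoint datum gives a finite Hecke-equivariant map from $M$ to a Siegel modular variety. By Zarhin's trick we may take the latter to have a smooth model $\mathscr A$. In case (c), we let $\mathscr A$ be the limpid integral canonical model of the adjoint Shimura variety, which is obtained by spreading out \cite{BST,MY}. We take $p$ so large that the toroidal compactification spreads out with relative normal crossings boundary. We also require that the Baily--Borel compactification spread out, with its ample bundle, to a normal projective scheme in which $\mathscr A$ is fiberwise dense. In both cases the following hold.
\begin{itemize}
\item[(S1)] The Hecke correspondences at $\ell$ are finite \'etale on $\mathscr A$. They extend to finite correspondences on a projective compactification $\mathscr A^*$, preserving an ample line bundle $\lambda$.
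\item[(S2)] Suppose that a point of $\mathscr A$ over the fraction field of a henselian discrete valuation ring does not extend to the ring. Then inertia has infinite image on the adjoint $\ell$-adic local system.
\item[(S3)] The special fiber has a finite Hecke-stable stratification, and on each stratum a power of $\lambda$ has a Hecke-invariant trivialization.
\end{itemize}
These are classical for Siegel varieties. In case (c), the two normalizations of $\mathscr A^*$ in a Hecke correspondence agree, with their ample bundles, outside codimension two. So they are isomorphic, which gives (S1). Abhyankar's lemma identifies the logarithm of inertia with a nonzero vector in a cone of the toroidal compactification, which gives (S2). For (S3), use the Ekedahl--Oort strata \cite{MY}: the bundle $\lambda$ comes from the stack of zips, whose stabilizers have finite character groups \cite{PWZ}.

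\begin{prop}\label{model}
There are a normal flat quasi-projective $\cO_L$-scheme $\cY$ with smooth generic fiber and an alteration $\cY_L\to M$ with the following properties.
\begin{enumerate}
\item The pullback of $\tM$ extends to a pro-finite \'etale cover of $\cY$.
\item Let $Y$ be the generic fiber of the $p$-adic completion of $\cY$, and let $M^\circ$ be its image in $M$. A classical point lies in $M^\circ$ if and only if it is unramified.
\item The set $M^\circ$ is compact and stable, and it contains every basic point of $\oM$.
\end{enumerate}
\end{prop}
We define $\mathbf M^\circ$ as the preimage of $M^\circ$.

\begin{proof}
By taking the normalization of a product, we may assume that $H$ is $\Q$-simple. If $H$ is isotropic, let $\cY$ be the normalization of $\mathscr A$ in $M$. Then (1) and (2) follow from (S1) and (S2).

If $H$ is anisotropic, choose $\cY$ projective and strictly semistable, with geometrically connected fibers \cite{dJ}. We claim that every classical point $z$ is unramified. After enlarging $L$, inertia acts through $\exp(\mathbb Z_\ell N)$ for a nilpotent $N$. Choose $g\in\Lambda$ with $\Ad(g)N=\ell^2N$. The images in $M$ of the points $g^nz$, $n\ge0$, are defined over unramified extensions of $L$. So they lift to $\cY$ over extensions of bounded ramification index. Their inertia logarithms are $\ell^{2n}N$.

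By Abhyankar's lemma, the inertia logarithm at a point of $\cY$ is $K_\ell$-conjugate to $\sum_i v(t_i)N_i$. Here the $t_i$ are local equations of the components of the special fiber, and the tuple $(N_i)$ comes from a finite list. For bounded ramification index the numbers $v(t_i)$ take finitely many values. Since $\ell^{2n}N\to0$, we get $N=0$. The claim, applied to points reducing to smooth points of the special fiber, shows that all $N_i$ vanish. Purity of the branch locus gives (1), and (2) holds with $M^\circ=M$.

In both cases $M^\circ$ is a compact analytic domain, so (2) implies that it is stable. The last assertion needs proof only in the isotropic case. At a basic classical point, $D_{\mathrm{pst}}(\mathbb V_p)$ is isoclinic, so its monodromy operator vanishes. The point then has potentially good reduction, by \cite{CI} in case (b) and by the definition of the models of \cite{MY} in case (c). Such points are dense in the open basic locus of $\oM$.
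\end{proof}

\section{Periodic points}\label{periodic}
In this section $H$ is $\Q$-simple.

\subsection{Hecke symmetries close to the identity.}
Fix a compact neighborhood $M'$ of $M^\circ$ in $M$. Using finitely many \'etale charts, choose polydiscs $D_w$ of a fixed small radius around the geometric points $w$ of $M'$. We require that the connection on $\cH$ be trivial on $D_w$ and that the period map $D_w\to\check X$ be an open immersion. In case (b) we also require that $D_w$ lie in a residue class of $\mathscr A$ when $w\in M^\circ$. Since $K_\ell$ is pro-$\ell$, these polydiscs lift to $\tM$.

Fix a small $\delta>0$. Every $\xi\in\cH_w$ with $\|\xi\|\le\delta$ exponentiates to an automorphism $\exp(\xi)$ of $D_w$ and of its filtered flat bundle. These automorphisms form a group. Let $\mathcal R$ be the variety of triples $(w,w',\alpha)$, where $\alpha:\cH_w\to\cH_{w'}$ is an inner isomorphism of filtered Lie algebras. Over the interior of $M'$, the exponential identifies $\{\|\xi\|<\delta\}$ with an open neighborhood of the identity section of $\mathcal R$.

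\begin{defn}
For a geometric point $w$ of $\tM$ above the interior of $M'$, let $\Gamma_w$ be the group of $\gamma\in\Lambda$ that agree near $w$ with $\exp(\xi_\gamma)$ for some $\xi_\gamma$ with $\|\xi_\gamma\|<\delta$. We call $w$ \emph{periodic} if $\Gamma_w$ is cocompact. We write $B\subseteq M$ for the image of the periodic points.
\end{defn}

The group $\Gamma_w$ meets $K_\ell$ trivially, so it is discrete. Invariance of the norm gives $\Gamma_{gw}=g\Gamma_wg^{-1}$. The next lemma shows that $B\subseteq M^\circ$, so $B$ is stable.

\begin{lem}\label{N}
Let $w$ be periodic. There is a connected analytic space $\cN\subseteq\tM$ containing $w$, without boundary, \'etale over $M$ and lying above $M^\circ$, on which the $\xi_\gamma$, $\gamma\in\Gamma_w$, extend to horizontal sections. They span a finite-dimensional $\Q_p$-Lie algebra $\fs$. Let $\fs_0\subseteq\fs$ be a small lattice, and put $\Gamma_n=\{\gamma\in\Gamma_w:\xi_\gamma\in p^n\fs_0\}$. Then:
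\begin{enumerate}
\item $\Gamma_n$ has finite index in $\Gamma_w$ and dense image in $\exp(p^n\fs_0)$;
\item on a given compact subset of $\cN$, every $\gamma\in\Gamma_n$ acts as $\exp(\xi_\gamma)$ once $n$ is large;
\item a connected subset of $\cN$ on which $\|\fs_0\|$ is bounded is relatively compact in $\cN$.
\end{enumerate}
In particular, all points of $\cN$ are periodic and give the same Lie algebra $\fs$.
\end{lem}

\begin{proof}
For a cocompact lattice $\Gamma$, put $\cN(\Gamma)=\{w':\Gamma\subseteq\Gamma_{w'}\}$. Choose generators $\gamma_i$ of $\Gamma$ and an open subgroup $K'_\ell\subseteq K_\ell$ contained in all $\gamma_i^{\pm1}K_\ell\gamma_i^{\mp1}$. Each $\gamma_i$ defines a map $\tM/K'_\ell\to\mathcal R$. Let $O$ be the open set on which each of these maps has the form $\exp(\xi_i)$ with $\|\xi_i\|<\delta$. The $\xi_i$ are horizontal, since Hecke correspondences preserve the filtered connection.

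For $w'\in\tM$ above $O$, there are unique $\gamma_i'\in K_\ell\gamma_i$ with $\exp(\xi_i)w'=\gamma_i'w'$. Moving $w'$ by $K'_\ell$ conjugates the tuple $(\gamma_i')$. The $K'_\ell$-conjugacy class of this tuple is a continuous function from $O$ to a profinite set, so it is constant on connected components. Moreover, $\Gamma$ has trivial centralizer in $K'_\ell$. Hence $\cN(\Gamma)$ maps isomorphically onto a union of components of $O$.

Consider a classical point of $\cN(\Gamma)$. An open subgroup of the Galois group fixes its image in $O$ and the values of the $\xi_i$. By the injectivity just proved, it fixes the point itself. So the point is unramified, and $\cN(\Gamma)$ lies above $M^\circ$. At this point the $\exp(\xi_\gamma)$ form a bounded subgroup of the points of an algebraic group over a finite extension of $\Q_p$. The closure of this subgroup is a compact $p$-adic Lie group. Taking $\Gamma=\Gamma_w$ and a classical point in the component of $w$, we obtain $\fs$ and (1).

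Let $\cN_n$ be the component of $\cN(\Gamma_n)$ containing $w$. Its closure in $\tM$ is compact and connected. On this closure $\Gamma_n$ still acts by exponentials, with $\|p^n\fs_0\|\le\delta$. So the closure lies in $\cN_{n+1}$. Put $\cN=\bigcup_n\cN_n$. Then (2) is clear. For (3), note that $\cN_n$ is open and closed in $\{\|p^n\fs_0\|<\delta\}$.
\end{proof}

\subsection{Uniformization near periodic points.}
Call a compact subset $V\subseteq\Omega/K_p$ \emph{small} if it is the image of a finite union of affinoids and the connected components of its preimage in $\cM$ are compact. Here $\cM$ is the local Shimura variety for $H^{\ad}$. The group $J$ acts properly on $\cM$ with quotient $\Omega/K_p$, so every point has a small neighborhood. The preimage $M_V$ of $V$ in $\oM$ is a compact analytic domain, so it has finitely many connected components.

\begin{prop}\label{unif}
Let $\cN$ and $\fs$ be as in Lemma \ref{N}.
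\begin{enumerate}
\item All points of $\cN$ are basic. There is an \'etale map $u:\cN\to\cM$, compatible with the $K_p$-torsors and with $\pi$, which identifies $\fs$ with $\Lie J$.
\item Let $V$ be small. Every connected component $\cW$ of the preimage of $V$ in $\cN$ is finite \'etale over a component of its preimage in $\cM$, and maps onto a component of $M_V$. In particular, $B$ is open and closed in the basic locus.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} We show that each $\xi\in\fs$ comes from a global section of $\cE$ over $\cN$. Take a classical point, with a neighborhood as in (P3). For large $n$, the group $\Gamma_n$ acts on this neighborhood and on $\mathbb V_p$, hence on $D$. So $\exp(\ad\,\xi_\gamma)$ preserves $D$ and commutes with $\varphi$ and $N$. Since $D$ is a semisimple Lie algebra, $\xi_\gamma\in D^{\varphi=1,N=0}$. This proves the claim at classical points.

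In general, $\xi$ gives a section of $\cE/\cE(-2\infty)$. The bundle $\cE(-2\infty)$ has negative slopes. So a lift to $\cE$ is unique, and the obstruction to lifting is a section of the relative $H^1$ of $\cE(-2\infty)$. This relative $H^1$ is separated \cite[Proposition II.3.5]{FS}. The obstruction therefore vanishes on a closed subset of $\cN$ containing the classical points, that is, everywhere.

\textbf{Step 2.} We show that, at a $C$-point $w$, the $C$-span $\fs_C\subseteq\cH_w$ is semisimple, and that its projection to each simple factor is zero or surjective.

Suppose the adjoint datum is of abelian type. Then $\Gamma_w$ acts by quasi-isogenies on the reduction $A_0$ of the abelian variety at $w$. Its Zariski closure in $(\mathrm{End}(A_0)\otimes\Q)^\times$ has dimension $\dim H$, as one sees on the $\ell$-adic Tate module. The action on horizontal sections over $D_w$ comes from the faithful action on crystalline cohomology. So $\fs_C=\cH_w$.

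Otherwise $H$ has type $D_n$ with $n\ge4$, $E_6$ or $E_7$. All simple factors of $\Lambda$ then have rank at least two. Apply Margulis's arithmeticity and superrigidity theorems \cite[Chapters VIII, IX]{Ma} to the irreducible factors of a finite index subgroup of $\Gamma_w$. They show that the Zariski closure of any linear image of $\Gamma_w$ in characteristic zero has semisimple identity component, with simple factors of this same type. The claim follows.

\textbf{Step 3.} Write $H^{\ad}_{\Q_p}=\prod_v\mathrm{Res}_{F_v/\Q_p}H_v$ with $H_v$ absolutely simple, and correspondingly $\cE=\bigoplus_v\cE_v$. Let $G'$ be the product of the factors on which $\fs$ is nonzero. Let $\cM'$ and $J'$ be attached to $G'$ as in (P4).

The $F_v$-linear Killing form of $\cE_v$ takes constant values in $F_v$ on global sections. If $v$ occurs in $G'$, Step 2 gives $\dim H_v$ elements of $\fs$ with nonzero Gram determinant. They form an $F_v\otimes\cO$-basis of $\cE_v$ at every point. So the $G'$-bundle is basic on all of $\cN$.

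Each trivialization of this bundle gives a homomorphism $\fs\to\Lie J'$ whose centralizer in $J'$ is trivial. Since $\fs$ is semisimple, the $J'$-conjugacy class of this homomorphism is locally constant. Fix a representative $\iota$. There is a unique trivialization over $\cN$ that gives $\iota$, and it defines a map $u:\cN\to\cM'$. The composite of $u$ with the de Rham period map is the period map of the $G'$-part of $\cH$. So $u$ is smooth.

The function $\|\fs_0\|$ is bounded above compact subsets of $\cM'$. By Lemma \ref{N}(3), each connected component of the preimage of a compact domain is compact, hence proper over that domain. In particular, the components of the fibers of $u$ are proper. They embed in a finite layer of $\tM$, so they are projective varieties with trivial $\ell$-adic monodromy. Over $\mathbb C$ they therefore lift to the bounded domain $X^+$, so they are points.

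Thus $u$ is \'etale and $\dim\cM'=d$. This means that $G'$ contains every factor on which $\mu$ is nontrivial. Hence $\cN$ is basic, and $u$ maps onto a component $\cM^0$ of $\cM'$. We also obtain (2), with $\cM'$ in place of $\cM$: each $\cW$ is compact, and its image in $M_V$ is open because $\cN$ has no boundary.

\textbf{Step 4.} It remains to prove $\fs_C=\cH_w$. Indeed, this gives $G'=H^{\ad}$, and then $\iota(\fs)=\Lie J$ by dimension. Let $J''$ be the product of the factors of $J'$ on which $\mu$ is nontrivial. By (P4), a finite index subgroup $J^0\subseteq J''$ preserves $\cM^0$.

Fix $y\in\Omega(C)$. Each point of $B_\infty$ above $y$ determines a semisimple subalgebra of $H^0(\cE_y)$, and hence the orthogonal projector onto it for the Killing form. By (2), finitely many compact sets $\cW_\infty$ cover these points. So the projectors form a bounded set. Since $u$ is onto $\cM^0$, this set contains the $J^0$-orbit of the projector onto $\iota(\fs)$. By Lemma \ref{bounded}, each isotropic simple factor of $J''$ normalizes $\iota(\fs)$. As $\iota(\fs)$ has nonzero projection to the Lie algebra of that factor, it contains that Lie algebra.

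Consequently there is a nonempty open subset of $\fs_0$ each of whose elements projects into the Lie algebra of an anisotropic maximal torus of $J''$. The $\gamma$ with $\xi_\gamma$ in this subset contain a coset of some $\Gamma_n$, so they are Zariski dense in $H_{\Q_\ell}$. Let $\Phi$ be the root system of $H$. Extensions of $\Q_\ell$ of bounded degree contain only finitely many roots of unity. We may thus choose such a $\gamma$ for which the eigenvalues $\alpha(\gamma)$, $\alpha\in\Phi\cup\{0\}$, are distinct modulo roots of unity.

The anisotropic torus fixes a point of $\check X$. This point is admissible, since the corresponding modified bundle reduces to that torus and so is semistable. By (P4) the point lifts to $\cM^0$, and then to some $w'\in\cN(C)$. For large $n$, the element $\gamma^{p^n}$ fixes $w'$. By the complex uniformization, $\gamma^{p^n}$ is conjugate to an element of $H(\Q)$, and it acts on $\cH_{w'}$ with the eigenvalues of $\Ad(\gamma^{p^n})$. So $\ad\,\xi_\gamma$ has $|\Phi|+1$ distinct eigenvalues. Hence $\fs_C$ projects nontrivially to every simple factor, and no two of these projections factor through the same simple ideal of $\fs_C$. By Step 2, $\fs_C=\cH_w$.
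\end{proof}

For general $H$, we define $B$ as the product of the periodic loci of the $\Q$-simple factors.

\section{Monodromy}\label{monodromy}
For a closed point $x$ of the special fiber of $\cY$, let $]x[\,\subseteq Y$ be its tube. Fix a $K_\ell$-invariant norm on $\Lie\Lambda$, and put
\[
\nu(x)=\bigl\|\log(\mathrm{Frob}_x)/\deg x\bigr\|.
\]

\begin{lem}\label{montel}
If $\nu(x)=0$, then $]x[$ maps into $B$.
\end{lem}
\begin{proof}
We may assume that $H$ is $\Q$-simple and that $x$ is rational. Frobenius is trivial, so the map $]x[\,\to M$ lifts to a map $s:\,]x[\,\to\tM$ defined over $L$. For $g\in\Lambda$, let $s_g:\,]x[\,\to M^\circ$ be induced by $gs$. The Hecke action identifies the pullbacks of $\omega$ and $\cH$ along $s_g$ with their pullbacks along $s_1$. These identifications are isometries defined over $L$.

Choose finitely many sections over $L$ of a power $\omega^m$ which embed $M$, and finitely many sections which generate $\cH\otimes\omega^m$. Their pullbacks along the $s_g$ are uniformly bounded. The field $L$ is locally compact, and every affinoid in $]x[$ is relatively compact in a larger one. So these pullbacks form a precompact family on each affinoid.

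Let $w$ be a geometric point of $]x[$. It follows that the points of $\mathcal R$ defined by the $g\in\Lambda$ at $s(w)$ form a precompact set. Hence there are finitely many $g_i$ such that each of these points differs from that of some $g_i$ by an exponential with $\|\xi\|<\delta$. This says that $\Lambda=\bigcup_iK_\ell\,g_i\,\Gamma_{s(w)}$.
\end{proof}

\begin{prop}\label{spec}
Let $\mathcal K\subseteq M^\circ$ be nonempty, compact and stable. Then there is a point $\eta\in Y$ above $\mathcal K$ whose reduction specializes to a closed point $x$ such that $]x[$ maps into $B$.
\end{prop}

\begin{proof}
Consider the points of the adic space of $M^\circ$ whose rank one generization lies in $\mathcal K$. They form a closed stable subset of a spectral space. Choose a minimal nonempty closed stable subset $\mathcal Z$ of it. Let $Z\subseteq\cY_k$ be the specialization of the preimage of $\mathcal Z$ in $Y$. It is closed. By Lemma \ref{montel}, it suffices to find a closed point $x\in Z$ with $\nu(x)=0$.

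Every nonempty constructible subset of these adic spaces contains a classical point. Comparisons between the Frobenius elements at the specializations of a point and of a Hecke translate may therefore be made at classical points, where $\rho_{gz}=g\rho_zg^{-1}$.

\textbf{Step 1.} It is enough to show that $\nu$ is bounded on the closed points of $Z$. Indeed, take a closed point of the preimage of $\mathcal Z$, with specialization $x$. By the preceding remark, the norm of each $\Lambda$-conjugate of $\log(\mathrm{Frob}_x)/\deg x$ is a value of $\nu$ on $Z$. Lemma \ref{bounded} then gives $\nu(x)=0$.

\textbf{Step 2.} Let $Z_1$ be the image of $Z$ in the model for the product of the isotropic factors. The Hecke correspondences act on this model, and the other factors are proper. So $Z_1$ is a minimal nonempty closed Hecke-stable subset. We claim that it is finite.

By minimality, $Z_1$ maps into a single stratum of (S3). So a power of $\lambda$ has an invariant nowhere vanishing section $h$ on $Z_1$. Let $Z_1^*$ be the normalization of $\mathscr A^*$ in the function fields of $Z_1$. If $\dim Z_1>0$, ampleness forces $h$ to vanish along some boundary divisor of $Z_1^*$.

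Consider the extensions to the $\ell$-adic tower of the valuations of all such divisors, normalized by $v(h)=1$. By (S1) the group $\Lambda$ permutes them, and $K_\ell$ has finitely many orbits. Let $N_v\in\Lie\Lambda$ be the logarithm of inertia, taken with respect to the Kummer character of an element of valuation $1$. Then $N_{gv}=\Ad(g)N_v$, so the $N_v$ form a bounded $\Lambda$-stable set. They vanish by Lemma \ref{bounded}, which contradicts (S2).

Thus $Z_1$ is finite, and $Z$ is proper. In particular, the isotropic factors contribute a bounded amount to $\nu$.

\textbf{Step 3.} Consider an anisotropic factor, and replace $\cY$ and $Z$ by their projections to it. Let $\mathbb V_\ell$ be the adjoint local system on the special fiber. At the reduction of a special point, the reciprocity law shows that its Frobenius eigenvalues are Weil numbers of weight zero which are units away from $p$. On each irreducible component of $\cY_k$, every irreducible constituent of $\mathbb V_\ell$ is a constant twist of one with determinant of finite order. Lafforgue's theorem \cite[VII.6, VII.7]{La} and the connectedness of $\cY_k$ show that the eigenvalues have the same properties at all closed points.

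Fix an embedding of $\overline\Q\subseteq\overline\Q_\ell$ into $\overline\Q_p$. On every smooth variety mapping to the special fiber, $\mathbb V_\ell$ has a crystalline companion, that is, an overconvergent $F$-isocrystal with the same Frobenius polynomials \cite{Ab,Ke}. So the Newton polygon of $\mathbb V_\ell$ is a constructible semicontinuous function on $\cY_k$. It induces a Hecke-invariant function on the adic space of $M$. By the minimality of $\mathcal Z$, it is constant on $Z$.

Let $Z'$ be a smooth projective alteration of a component of $Z$. On $Z'$ the companion has a slope filtration, and this filtration is overconvergent because $Z'$ is proper. So its irreducible constituents are isoclinic. This holds for every choice of embedding. Take an irreducible constituent of $\mathbb V_\ell|_{Z'}$ and twist it to have determinant of finite order. Its Frobenius eigenvalues then have absolute value one at all places, so they are roots of unity. Their orders are bounded, and the monodromy is finite by the theorems of Chebotarev and Burnside.

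Finally, $\mathbb V_\ell|_{Z'}$ is pure, hence geometrically semisimple \cite[3.4.1]{De}. So its geometric monodromy is finite, and $\nu$ is bounded on $Z$.
\end{proof}

\section{The discrete part}\label{discrete}

\begin{thm}\label{basic}
The set $B$ is the whole basic locus of $\oM$. For every geometric point $y$ of $\Omega$, the fiber of $\oM_\infty$ over $y$ is a profinite set in which every $\Lambda$-orbit is dense.
\end{thm}

\begin{proof}
We may assume that $H$ is $\Q$-simple. Let $F_y$ be the fiber of $B_\infty$ over $y$.

\textbf{Step 1.} We describe the orbit closures in $F_y$. Let $V$ be a small neighborhood of the image of $y$. By Proposition \ref{unif}, the preimage of $B\cap M_V$ in $\tM$ is a finite disjoint union of sets $\Lambda\cW$. The stabilizer $\Gamma_\cW$ of $\cW$ in $\Lambda$ is discrete, since $\cW$ embeds in a finite layer of $\tM$. It contains $\Gamma_n$ for large $n$, necessarily with finite index.

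For small $\epsilon$, let $A\subseteq J$ be the exponential of the lattice $\{\xi\in\fs:\sup_\cW\|\xi\|\le\epsilon\}$. This is a compact open subgroup normalized by $\Gamma_\cW$. It acts on $\cW_\infty=\cW\times_\cM\cM_\infty$, and a finite index subgroup of $\Gamma_\cW$ acts through a dense subgroup of $A$. The quotient $\cW_\infty/A$ is finite \'etale over the preimage of $V$ in $\Omega$.

It follows that $F_y$ is profinite and is a finite disjoint union of open orbit closures. Those which meet $\cW$ correspond to the $\Gamma_\cW$-orbits on $(\cW_\infty/A)_y$. So the number $m$ of orbit closures in $F_y$ is locally constant in $y$. Since $\Omega$ is connected, $m$ does not depend on $y$.

At each point of $F_y$ we have $\fs=H^0(\cE_y)$. So a small compact open subgroup $A_y$ of the automorphism group of $\cE_y$ acts on $F_y$ by exponentials. This action is free and has finitely many orbits. It commutes with Hecke correspondences and preserves each orbit closure. An element of $K_p$ that is close to $1$ and fixes $y$ defines an element of $A_y$. Its two actions on $F_y$ agree, because they agree on the fiber of $\cM_\infty$.

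\textbf{Step 2.} We set up a fixed point count. Choose a compact, symmetric, $K_\ell$-bi-invariant generating subset of $\Lambda$ containing $1$. Let $\theta$ be the associated Hecke correspondence, and let $D$ be its degree. Write $a,b$ for the two projections of its iterate $\theta^r$. On the $K_\ell$-invariants of an admissible unitary representation, $\theta/D$ is self-adjoint with spectrum in $(-1,1]$. So $(\theta/D)^r$ tends to the projection onto the $\Lambda$-invariants.

Let $T\subseteq H_{\Q_p}$ be an anisotropic maximal torus. It has $\chi$ fixed points on $\Fl$, where $\chi=\dim H^*(\check X)$. They lie in $\Omega$, since the corresponding bundles reduce to $T$. Choose a small open subgroup $T_0\subseteq T(\Q_p)\cap K_p$ that maps into $A_y$ for each fixed point $y$. The induced embedding of $T_0$ in $J$ is geometrically conjugate to its embedding in $H^{\ad}$. So the Weyl discriminant $\Delta(t)$ is the same in both groups. Choose a nonempty compact open set $S\subseteq T_0$ whose elements are strongly regular and pairwise non-conjugate in $H^{\ad}(\overline\Q_p)$. Normalize Haar measure by $\mathrm{vol}(T_0)=1$, and put
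\[
I=\int_S|\Delta(t)|\,dt>0.
\]

Let $(F,Q)$ be either $(M_\infty(C),K_p)$ or $(F_y,A_y)$ for a fixed point $y$. Let $n_r(F)$ be the number of $T_0$-orbits of points $w$ of the correspondence $\theta^r$ over $F$ with $b(w)\in S\,a(w)$. The $F_y$ are disjoint subsets of $M_\infty(C)$, so
\begin{equation}\label{ineq}
\sum_y n_r(F_y)\le n_r(M_\infty(C)).
\end{equation}
Let $S^Q$ be the union of the $Q$-conjugates of $S$, and let $T_Q$ be the centralizer of $T_0$ in $Q$. The set $S^Q$ is a union of cosets of an open normal subgroup $Q'\subseteq Q$. The group $Q$ acts freely on $F$, and conjugation gives a bijection $(Q/T_Q)\times S\to S^Q$. Therefore
\begin{equation}\label{count}
n_r(F)=\frac{[T_Q:T_0]}{[Q:Q']}\sum_{q\in S^Q/Q'}\#\Fix(q^{-1}\theta^r\mid F/Q').
\end{equation}
By the Weyl integration formula, $[T_Q:T_0]\cdot\#(S^Q/Q')/[Q:Q']=I$.

\textbf{Step 3.} We let $r\to\infty$. For $F=F_y$, the number of fixed points in \eqref{count} is a trace on the space of functions on the finite set $F_y/Q'$. The $\Lambda$-invariant functions form a space of dimension $m$, on which $q$ acts trivially. So $n_r(F_y)/D^r\to mI$.

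For $F=M_\infty(C)$, the quotient $F/Q'$ is a connected complex Shimura variety. A fixed point of $q^{-1}\theta^r$ on its Baily--Borel compactification gives an element of $H(\Q)$ which is regular and elliptic at $p$. Such an element lies in no proper rational parabolic subgroup, so there are no fixed points on the boundary. By regularity, the interior fixed points are nondegenerate. Each has index $+1$, since the correspondence is holomorphic. The Lefschetz formula \cite{GM} shows that their number is the alternating trace on intersection cohomology.

By Zucker's conjecture, proved in \cite{Lo,SS}, this cohomology is the space of harmonic $L^2$-forms. By strong approximation, the $\Lambda$-invariant forms are the $H(\mathbb R)$-invariant forms on $X^+$. They make up $H^*(\check X)$, which lies in even degrees, and $q$ acts trivially on them. So $n_r(M_\infty(C))/D^r\to\chi I$. Now \eqref{ineq} gives $\chi mI\le\chi I$, that is, $m\le1$.

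\textbf{Step 4.} Suppose that some basic point of $\oM$ is not in $B$. By Propositions \ref{model}(3) and \ref{unif}(2), its orbit closure $\mathcal K$ is a compact set of basic points of $M^\circ$, disjoint from $B$. Take $\eta$ and $x$ as in Proposition \ref{spec}. Then $\eta$ lies in the closure of $]x[$, so $\mathcal K$ meets the closure of $B$. This is impossible, since $B$ is closed in the basic locus.
\end{proof}

\section{The continuous part}\label{cts}
Fix a modular form $f$ on $\oM$. For $w\in M$, choose a lift $w_\infty\in M_\infty$ and put
\[
\psi(w)=\max\{|f(w')|:w'\in\oM_\infty,\ \pi(w')=\pi(w_\infty)\}.
\]
This is independent of the lift and invariant under Hecke correspondences. We also write $\psi$ for its pullbacks.

Fix $y\in\Fl(C)$. Choose a big cell $\mathbb A^d\subseteq\Fl$ containing $y$, and a closed polydisc $P$ in it centered at $y$. Shrink $K_p$ so that it preserves $P$. Over $P$, the map $\pi$ has coordinates $\pi_1,\dots,\pi_d$, and $\omega$ has a generator $e$ pulled back from $\Fl$. We may assume that $|e|=1$.

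\begin{lem}\label{maxp}
Let $U$ be a smooth connected affinoid over a complete algebraically closed extension $C'$ of $C$. Let $U\to M$ be a map with $\pi(U_\infty)\subseteq P$. For every $a\in\cO(U)$, the function $|a|\psi$ attains its supremum on the Shilov boundary of $U$.
\end{lem}

\begin{proof}
We work over $C'$. For $\epsilon\in C'$ with $|\epsilon|$ less than the radius of $P$, put
\[
W_\epsilon=\{(u,w)\in U_\infty\times\oM_\infty:\ \pi(w)\in\mathbb A^d,\ |\pi_i(w)-\pi_i(u)|\le|\epsilon|\text{ for all }i\}.
\]
We must show that the maximum of $|af|$ on $W_0$ is attained above the Shilov boundary of $U$. The sets $W_\epsilon$ are compact and decrease to $W_0$. So it suffices to prove the same statement for $W_\epsilon$ with $\epsilon\ne0$.

In the adic topology, $W_\epsilon$ is a quasi-compact open set. It is therefore the preimage of a compact analytic domain $W\subseteq U_n\times\oM_n$ at a finite level. Value groups in the tower are torsion over those at finite level. So, locally on $W$, some power of $\omega$ has a generator of norm one. Cover $W$ by finitely many affinoids on which this holds. Their Shilov boundaries give a finite set $\Xi\subseteq W$ on which $|s|$ attains its maximum $\|s\|$, for every
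\[
s\in\cO(U_n)\otimes H^0(\oM_n,\omega^m),\qquad m\ge0.
\]
The completed residue field of each point of $\Xi$ has value group $|C'^\times|$, and its reduction has transcendence degree $\dim U+d$. Replace $\Xi$ by a minimal subset that still computes all the norms $\|s\|$. We show that every $\zeta\in\Xi$ lies above the Shilov boundary of $U$.

By minimality, there is an $s_0$ with $|s_0(\zeta)|=1$ and $|s_0|<1$ on $\Xi\smallsetminus\{\zeta\}$. Since $\omega$ is big, the ratios $s/s'$ of sections of equal weight are dense in the completed residue field of $\zeta$. Take such a ratio of absolute value one. After multiplying $s$ and $s'$ by a constant and by a high power of $s_0$, we have
\[
|s(\zeta)|=\|s\|=|s'(\zeta)|=\|s'\|=1.
\]
Lift $\zeta$ to a geometric point of $W_\epsilon$, and let $\kappa$ be the residue field of its valuation ring. We have shown that the residues in $\kappa$ of the functions $s/e^m$ with $\|s\|\le1$ generate a field of transcendence degree $\dim U+d$.

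Let $R\subseteq\kappa$ be the ring generated by the residues of the power-bounded functions on $U$ and of the $d$ functions $(\pi_i(w)-\pi_i(u))/\epsilon$. Since $\oM$ is proper, every valuation ring of $\kappa$ containing $R$ defines an adic point of $U_\infty\times\oM_\infty$. This point lies in $W_\epsilon$, so $|s/e^m|\le1$ there whenever $\|s\|\le1$. Hence the residues of these functions $s/e^m$ are integral over $R$. It follows that the residues of the power-bounded functions on $U$ have transcendence degree $\dim U$. This means that $\zeta$ lies above a Shilov point of $U$.
\end{proof}

\begin{prop}\label{limit}
Let $\eta\in Y$ have a lift to $Y_\infty$ with period $y$. Suppose that the reduction of $\eta$ specializes to a closed point $x\in\cY_k$. If $c<\psi(\eta)$, then every open neighborhood $O$ of $\eta$ contains a point $w\in\,]x[$ with $\psi(w)>c$.
\end{prop}

\begin{proof}
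Shrink $O$ so that it lies above the interior of $P$. Choose a connected affinoid domain $U\subseteq O$ containing $\eta$ and reducing into an affine open subset of $\cY_k$. By localizing, arrange that every irreducible component of the reduction of $U$ passes through the reduction of $\eta$. Lemma \ref{maxp} gives a Shilov point $\eta^+$ of $U$ with $\psi(\eta^+)>c$. Its reduction in $\cY_k$ specializes to $x$.

The reduction $\kappa$ of the completed residue field of $\eta^+$ is a function field of dimension $d$ over $k$. Choose a divisorial valuation $v$ of $\kappa$ with center $x$ on $\cY_k$. Choose rational functions $h_1,\dots,h_{d-1}$ on $\cY_C$ whose residues in $\kappa$ are $v$-units and give a transcendence basis of the residue field of $v$. Let $C'$ be a completed algebraic closure of $C(h_1,\dots,h_{d-1})$ for the Gauss norm. The generic fiber of $(h_1,\dots,h_{d-1})$ gives a smooth curve over $C'$ mapping to $\cY_C$. It has a point $\zeta$ of type $2$ above $\eta^+$, and a tangent direction at $\zeta$ above $v$. Points in this direction that are close to $\zeta$ map into $]x[\,\cap\,O$.

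By semistable reduction, $\zeta$ has a neighborhood lying above $P$ which consists of $\zeta$, open discs, and finitely many open annuli. We may assume that one of the annuli lies in the chosen direction. By Riemann--Roch, the residue curve of $\zeta$ has a nonconstant rational function which vanishes only in the chosen direction and has a pole in the direction of each other annulus. Lift it to a function $t$ which is a unit on the affinoid obtained by removing the directions of its zeros and poles.

For $r<1<R$ in $|C'^\times|$ close to $1$, extend this affinoid along the removed directions to the affinoid $U_{r,R}$ on which $r\le|t|\le R$. Its Shilov boundary consists of one point $\zeta_r$ in the chosen direction, where $|t|=r$, and of points where $|t|=R$. Lemma \ref{maxp}, with $a=t^{-N}$, gives
\[
\psi(\eta^+)\le\max\bigl(r^{-N}\psi(\zeta_r),\ R^{-N}\textstyle\max_{\oM}|f|\bigr).
\]
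We may assume $c\ge0$. Fix $R$, and choose $N$ so large that the second term is less than $\psi(\eta^+)$. Then $\psi(\zeta_r)\ge r^N\psi(\eta^+)>c$ for $r$ close to $1$. Take $w$ to be the image of $\zeta_r$.
\end{proof}

\section{Proof of the main theorem}\label{proof}
\subsection{Fibers of the period map.}
For a modular form $f$ on $\oM$ and $w\in M$, put $\phi(w)=\sup_{g\in\Lambda}|f(g\tilde w)|$, where $\tilde w\in\tM$ is any lift of $w$.

\begin{lem}\label{cont}
The function $\phi$ is continuous on $M^\circ$.
\end{lem}
\begin{proof}
By uniform approximation, we may assume that $f$ is defined over $L$. Since $Y$ is compact, it suffices to prove continuity on $Y$. After a normalized admissible blow-up, cover the completion of $\cY$ by finitely many affine opens $\mathrm{Spf}\,R$ on whose generic fibers $\omega$ has a generator $e_0$. By Proposition \ref{model}, the $\ell$-adic tower gives an ind-finite \'etale $R$-algebra $\widetilde R$. The functions $g^*f/e_0$ are uniformly bounded, so after rescaling $e_0$ they lie in $\widetilde R$. The ideal they generate is $K_\ell$-stable, so it descends to $R$. Since $R$ is noetherian, it has finitely many generators $a_i\in R$. On this chart, $\phi=|e_0|\max_i|a_i|$.
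\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $K$ so small that $f$ is defined on $\oM$ and Section \ref{cts} applies to $y$. Write $z$ also for its image in $M^\circ$. Clearly $\phi\le\psi$, and it suffices to prove $\phi(z)=\psi(z)$. By Theorem \ref{basic}, we have $\phi=\psi$ on $B$.

Suppose that $\phi(z)<c<\psi(z)$. Let $\mathcal K\subseteq M^\circ$ be the closure of the orbit of $z$. Every point of $\mathcal K$ has a lift with period $y$, so $\psi$ is constant on $\mathcal K$. By Lemma \ref{cont}, so is $\phi$. Take $\eta$ and $x$ as in Proposition \ref{spec}. Apply Proposition \ref{limit} to the neighborhood $\{\phi<c\}$ of $\eta$. We obtain a point $w\in\,]x[$ with $\phi(w)<c<\psi(w)$. But $w$ maps into $B$, a contradiction.

On the compact space $\pi^{-1}(y)\cap\mathbf M^\circ$, the functions $\log|f|$ separate points and are closed under addition. By the existence theorem for Shilov boundaries \cite{Ba}, there is a smallest nonempty closed set on which all of them attain their maxima. By the equality just proved, every orbit closure contains this set.
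\end{proof}

\subsection{Central leaves.}
The models in Theorem \ref{HO} form a $G(\mathbb A_f^p)$-equivariant tower with finite \'etale transition maps. We need only one further property:
\begin{itemize}
\item[(L)] If $x'\in C(x)(k)$, then $x$ and $x'$ are the reductions of $C$-points $z$ and $z'$ of the Shimura variety of infinite level with $\pi(z)=\pi(z')$.
\end{itemize}
For the models of \cite{PR}, the formal neighborhoods of $x$ and $x'$ are by definition isomorphic to the same formal neighborhood in an integral local Shimura variety, compatibly with the shtukas. For those of \cite{MY}, they are the deformation spaces of isomorphic apertures. In either case, corresponding lifts have isomorphic $p$-adic realizations, with the same Hodge--Tate filtration. Matching the level structures at $p$ gives (L).

\begin{proof}[Proof of Theorem \ref{HO}]
Choose $C\cong\mathbb C$ so that it induces the given place of the reflex field. Let $Z\subseteq\mathscr S_k$ be the reduced Zariski closure of the prime-to-$p$ Hecke orbit of $x$. Let $\mathbf S$ be the preimage, at infinite level, of the generic fiber of the completion of $\mathscr S$. It is compact, and its classical points at finite level are unramified.

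For $w\in\mathbf S$, put $\delta_Z(w)=\max_i|a_i(w)|$, where the $a_i$ are local generators of the ideal of $Z$ in the model. This function is continuous. It is $G(\mathbb A_f^p)$-invariant, because the Hecke correspondences are \'etale and preserve $Z$. Moreover, $\delta_Z(w)<1$ if and only if $w$ reduces into $Z$.

Let $x'\in C(x)(k)$, and choose $z,z'$ as in (L). By the density assumption, $G(\mathbb A_f^p)$ has dense orbits on the set $\overline{G(\Q)_+}\backslash G(\mathbb A_f)$ of connected components. By compactness, the closure of the $G(\mathbb A_f^p)$-orbit of $z$ contains a point $z''$ in the connected component of $z'$. We have $\pi(z'')=\pi(z')$.

Up to translation by $G(\mathbb A_f)$, this component is the image of $\mathbf M$. By Theorem \ref{main}, the closures of the $H(\Q_\ell)$-orbits of $z''$ and $z'$ meet. Therefore $\delta_Z(z')=\delta_Z(z'')=\delta_Z(z)<1$, and $x'\in Z$.
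\end{proof}

\subsection{Special cases.}
\begin{proof}[Proof of Corollary \ref{special}]
At a hyperspecial prime $G$ is unramified, so $G(\Q)$ is dense in $G(\mathbb R)\times G(\Q_p)$ \cite{Sa}. Condition $(\dagger)$ holds by (c), (b) and (a) in the three cases respectively. In the first two cases the limpid integral canonical models exist by \cite{MY}. Now apply Theorem \ref{HO}.
\end{proof}

\end{document}
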